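\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[Waring Problem]{Waring Problem for Arbitrary Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Waring's problem asks for a uniform bound on the number of powers needed
to represent an integer. Its analogue for a group word $w$ has been solved
in finite simple and quasisimple groups, and here we solve it in the class
of all finite groups.

We show that a non-trivial word $w$ in a free group $F$ has bounded width
in finite $d$-generator groups, for every $d$, if and only if
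$w\notin F''(F')^p$ for every prime $p$. Equivalently, these are exactly
the non-trivial words whose verbal subgroup is closed in every finitely
generated profinite group. Jaikin-Zapirain proved that the condition is
necessary, and its sufficiency answers a question of Segal. In particular,
all Engel words have bounded width.
\end{abstract}

\maketitle

\section{Introduction}

By Hilbert's solution of Waring's problem, the number of $k$th powers needed
to represent a natural number is bounded in terms of $k$. In the
group-theoretic version, powers are replaced by the values of a \emph{word}
$w$, that is, an element of a free group $F$. We write $w(G)$ for the set of
values of $w$ in a group $G$. The \emph{width} of $w$ in $G$ is the least $f$
such that every element of the verbal subgroup $\gen{w(G)}$ is a product of
at most $f$ elements of $w(G)\cup w(G)^{-1}$.

For groups close to simple ones the picture is clear. A fixed word $w\ne1$
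has bounded width in finite simple groups \cite{LiSh}. In the large ones its
width is at most $3$ by \cite{Sh}, and at most $2$ by \cite{LST1}. Larsen,
Shalev and Tiep \cite{LST2} showed that $w(G)^3=G$ for all large finite
quasisimple groups $G$, and that here $3$ cannot be lowered to $2$. See
\cite{N2} for groups without abelian composition factors.

What happens in an arbitrary finite group? The width must now be allowed to
depend on the number $d$ of generators. Even so, it need not be bounded:
Roman'kov \cite{Ro} found that $[[x_1,x_2],[x_3,x_4]]$ has unbounded width in
finite $p$-groups with a fixed number of generators. Call $w\in F$ a
\emph{J-word} if
\[
w\notin F''(F')^p\quad\text{for every prime }p,
\]
or equivalently if $w$ is not a law in any of the groups $C_p\wr\Z$.
Jaikin-Zapirain \cite{Ja} proved that a non-trivial word has bounded width in
finite $d$-generator $p$-groups, for all $d$, exactly when it lies outside
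$F''(F')^p$. So among non-trivial words only J-words can have bounded width
in finite groups. Segal asked whether they all do; see
\cite[Chapter 4]{Se2} and the survey \cite{N1}.

The answer was known for several families. Segal \cite{Se1} treated
commutators in soluble groups. Nikolov and Segal \cite{NS1} then treated, in
all finite groups, the words $[x_1,\dots,x_k]$ and the words defining locally
finite varieties, which was the key to their proof that finite index
subgroups of finitely generated profinite groups are open. Later they added
all words outside $F'$, including powers \cite{NS2}. To our knowledge the
question remained open even for the general Engel word $[x,y,\dots,y]$.

Theorem \ref{main} below gives a complete answer: \emph{every J-word has
bounded width in finite $d$-generator groups, and its verbal subgroup is closed
in every finitely generated profinite group.} The resulting classification of
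words is stated in Theorem \ref{class}.

We deduce this from a statement which needs no finite generation.
Theorem \ref{law} shows that \emph{if an abstract quotient of a profinite
group satisfies a J-word as a law, then it is an extension of a nilpotent
group by a locally finite group of finite exponent.} For finite and
residually finite groups this is a theorem of Burns and Medvedev \cite{BM},
which we use throughout.

The main difficulty is that a word equation need not lift through a chief
factor, because the linearized equation can degenerate. Our proof avoids
lifting such equations. Instead, we replace a given tuple of elements by a new
tuple, congruent to it modulo $\gen{w(G)}$, at which a certain finite set of
relators generates a \emph{nilpotent} subgroup. The argument of \cite{Ja} then
applies inside that subgroup. The congruence comes from the commutator
theorems of Nikolov and Segal \cite{NS3}, applied to an auxiliary subgroup with
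boundedly many generators; such theorems are applied to subgroups in a similar
spirit in \cite{NST}. A second round of the same construction, with virtually
soluble subgroups in place of nilpotent ones, passes from soluble groups to
all finite groups. It is there that we use the Waring theorem of \cite{LST2}.

Our proof depends on the classification of finite simple groups and on
Zelmanov's solution of the restricted Burnside problem. It does not give
explicit bounds.

\section{An upper bound for the width}

In this section we state the main results and reduce them to a problem on
tuples in finite groups. Subgroups generated by subsets of a profinite group
are always meant in the abstract sense. We write $x^y=y^{-1}xy$ and
$[x,y]=x^{-1}x^y$, and longer commutators are left-normed. If $X$ is a subset
of a group $G$, then $X^{[f]}$ denotes the set of products of at most $f$
conjugates in $G$ of elements of $X\cup X^{-1}$.

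\begin{thm}\label{main}
Let $w$ be a J-word. Then $\gen{w(G)}$ is closed in every finitely generated
profinite group $G$. For each $d$ there is an integer $f(w,d)$ such that $w$
has width at most $f(w,d)$ in every finite $d$-generator group.
\end{thm}

Let $\fB_e$ be the class of locally finite groups of exponent dividing $e$.
By Zelmanov's theorem \cite{Ze} it is a variety, and it contains every
profinite group of exponent dividing $e$.

\begin{thm}\label{law}
Let $w$ be a J-word. There are integers $c,e$ such that, for every profinite
group $G$, the abstract group $G/\gen{w(G)}$ is an extension of a nilpotent
group of class at most $c$ by a group in $\fB_e$.
\end{thm}

We first show that Theorem \ref{law} implies Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be a finitely generated profinite group. The subgroup $G^e$ generated
by the $e$th powers is open by \cite{NS2}, so $\gamma_{c+1}(G^e)$ is closed by
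\cite{NS1}. By Theorem \ref{law} the latter subgroup lies in $\gen{w(G)}$. To
prove that $\gen{w(G)}$ is closed we may therefore assume that $G$ is
virtually nilpotent.

Let $\Delta$ be a dense finitely generated subgroup. Every word has finite
width in a finitely generated virtually nilpotent group (\cite{Ro}; see also
\cite[Chapter 2]{Se2}), so $\gen{w(\Delta)}\subseteq w(G)^{[f]}$ for some $f$.
The set $w(G)^{[f]}$ is compact, and $\gen{w(\Delta)}$ is dense in the closure
of $\gen{w(G)}$. Hence $\gen{w(G)}=w(G)^{[f]}$ is closed.

In particular, $w$ has finite width in the free profinite group of rank $d$.
This bounds its width in all finite $d$-generator groups.
\end{proof}

The proof of Theorem \ref{law} relies on two known results. An
\emph{SB-group} is a group with a finite subnormal series, each factor of which
is abelian or lies in some $\fB_e$.

\begin{thm}[Burns--Medvedev \cite{BM}]\label{BM}
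For every J-word $w$ there are integers $c,e$ such that every SB-group
satisfying the law $w=1$ is an extension of a nilpotent group of class at most
$c$ by a group in $\fB_e$.
\end{thm}

For a finite group $G$, let $G_0$ be the intersection of the centralizers of
its non-abelian \emph{simple} chief factors. Thus $G_0=G$ if $G$ is soluble.
The next statement combines Theorems 1.1 and 1.2 of \cite{NS3}.

\begin{thm}[Nikolov--Segal]\label{NS}
Let $G$ be a finite $r$-generator group, and let $X\subseteq G$ satisfy
$|X|\le r$ and $G=G_0\gen X=G'\gen X$. Then $G'\subseteq X^{[f]}$, where $f$
depends only on $r$.
\end{thm}

From now until Section 5 we fix a J-word $w$, with $c$ and $e$ as in
Theorem \ref{BM}. That theorem shows that the SB-groups satisfying $w=1$ form
a variety, which we denote by $\fV$. Its finitely generated members are
virtually nilpotent, hence finitely presented. We write $\fV(H)$ for the
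verbal subgroup of a group $H$ defined by $\fV$.

Call a profinite group $G$ \emph{tame} if $G/\gen{w(G)}\in\fV$.
Theorem \ref{law} says that all profinite groups are tame. Let $F_m$ be free on
$x_1,\dots,x_m$, and put $R_m=\fV(F_m)$. Then $G$ is tame if and only if
$\rho(R_m)\le\gen{w(G)}$ for all $m$ and all homomorphisms
$\rho\colon F_m\to G$.

\begin{lem}\label{local}
For each $m$ there is a finitely generated subgroup $U\le R_m$ with the
following property. If $G$ is profinite, $\rho\colon F_m\to G$ is a
homomorphism, and the closure of $\rho(U)$ is tame, then
$\rho(R_m)\le\gen{w(G)}$.
\end{lem}

\begin{proof}
Write $F=F_m$ and $R=R_m$. The group $F/\gen{w(F)}\fV(R)$ is an extension of
one group in $\fV$ by another. It is thus an SB-group satisfying $w=1$, so it
lies in $\fV$. This means that $R\le\gen{w(F)}\fV(R)$.

Since $F/R$ is finitely presented, $R$ is the normal closure of finitely many
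elements $r_1,\dots,r_s$. These lie in $\gen{w(F)}\fV(U)$ for some finitely
generated $U\le R$. If the closure $Q$ of $\rho(U)$ is tame, then
$\rho(\fV(U))\le\fV(Q)\le\gen{w(Q)}$. So each $\rho(r_i)$ lies in the normal
subgroup $\gen{w(G)}$.
\end{proof}

For each $m$ we fix the following data, suppressing $m$ from the notation. Take
$U$ as in Lemma \ref{local}. Let $Y$ be a finite connected subgraph of the
Cayley graph of $F_m/R_m$ with respect to $x_1,\dots,x_m$, which contains the
vertex $1$ and the closed paths at $1$ spelled by a finite generating set of
$U$. For a vertex $v$ of $Y$, let $U_v\le R_m$ be the group of labels of closed
paths in $Y$ based at $v$. Then $U\le U_1$, each $U_v$ is finitely generated,
and
\begin{equation}\label{shift}
U_{v'}=U_v^{\,x_i}\qquad\text{for each edge $v\to v'$ of $Y$ labelled $x_i$.}
\end{equation}
Let $Z\subseteq R_m$ be a finite set which is a union of generating sets for
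the groups $U_v$.

\begin{lem}\label{compact}
Let $\fX$ be a class of finite groups closed under subgroups and quotients,
such that all inverse limits of groups in $\fX$ are tame. Let $G$ be a
profinite group. Suppose that for each $m$ there is an integer $f$ with this
property: for every finite continuous quotient $\bar G$ of $G$ and all
$g_1,\dots,g_m\in\bar G$, there is a homomorphism $\rho\colon F_m\to\bar G$ with
\[
\rho(U_1)\in\fX,\qquad
\rho(x_i)^{-1}g_i\in\bigl(\rho(Z)\cup w(\bar G)\bigr)^{[f]}\quad(1\le i\le m).
\]
Then $G$ is tame.
\end{lem}

\begin{proof}
Fix $g_1,\dots,g_m\in G$. Both conditions pass to quotients, so by compactness
there is $\rho\colon F_m\to G$ which satisfies them in every finite continuous
quotient. The closure of $\rho(U)$ is then tame, and Lemma \ref{local} gives
$\rho(R_m)\le\gen{w(G)}$. The set $(\rho(Z)\cup w(G))^{[f]}$ is compact, so it
contains each $\rho(x_i)^{-1}g_i$. As $Z\subseteq R_m$, it follows that
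$g_i\equiv\rho(x_i)$ modulo $\gen{w(G)}$. Hence every word in $R_m$ takes the
value $1$ at the image of $(g_1,\dots,g_m)$ in $G/\gen{w(G)}$.
\end{proof}

The last lemma of this section controls the effect of perturbing $\rho$. It is
the reason for using all base points of $Y$ at once.

\begin{lem}\label{path}
Let $\rho_0\colon F_m\to G$ be a homomorphism. Let $M_v\le G$, for $v$ a vertex
of $Y$, be subgroups with $M_{v'}=M_v^{\rho_0(x_i)}$ for each edge $v\to v'$
labelled $x_i$. Let $\delta_1,\dots,\delta_m\in\bigcap_vM_v$, and define $\rho$
by $\rho(x_i)=\rho_0(x_i)\delta_i$. Then $\rho(r)\in\rho_0(r)M_v$ for all
$r\in U_v$.
\end{lem}

\begin{proof}
We show by induction on length that if $\gamma$ labels a path in $Y$ ending at
$v$, then $\rho(\gamma)=\rho_0(\gamma)y$ with $y\in M_v$. If the path is
extended by one edge, to a vertex $v'$, then we have one of
\[
\rho(\gamma x_i)=\rho_0(\gamma x_i)\,y^{\rho_0(x_i)}\delta_i,\qquad
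\rho(\gamma x_i^{-1})=\rho_0(\gamma x_i^{-1})\,(y\delta_i^{-1})^{\rho_0(x_i)^{-1}}.
\]
In either case the factor following $\rho_0(\gamma x_i^{\pm1})$ lies in
$M_{v'}$.
\end{proof}

\section{Width results for nilpotent and soluble groups}

In this section we prove the following case of Theorem \ref{law}.

\begin{thm}\label{sol}
Every prosoluble group is tame.
\end{thm}

The proof needs two lemmas. The first is due to Jaikin-Zapirain \cite{Ja}. We
give a proof by his method, since it is important that all primes are treated
at once.

\begin{lem}\label{nil}
Every pronilpotent group $G$ is tame.
\end{lem}

\begin{proof}
1) Membership in $\fV$ can be tested on finitely generated subgroups. So we may
assume that $G$ is the closure of an image of $F=F_m$. Let $L$ be the smallest
normal subgroup of $F$ with $F/L\in\fB_e$. It has finite index; let
$g_1,\dots,g_s$ generate it. Put $n=c+1$ and $\Delta=F*\gen z$. Let $T$ be the
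normal closure of $z$ in $\Delta$, and let
\[
T_1=T'\,[T,\underbrace{L,\dots,L}_{n+1}].
\]
By the three subgroup lemma $[T,\gamma_{n+1}(L)]\le T_1$, so
$T_1\gamma_{n+1}(L)$ is normal in $\Delta$. The quotient of $\Delta$ by
$\gen{w(\Delta)}T_1\gamma_{n+1}(L)$ is an SB-group satisfying $w=1$. By
Theorem \ref{BM}, the image of $L$ lies in a normal subgroup of class at most
$c$. So for each sequence $I=(i_1,\dots,i_n)$ we can write
\[
[z,g_{i_1},\dots,g_{i_n}]=v\gamma\tau,\qquad
v\in\gen{w(\Delta)},\quad \gamma\in\gamma_{n+1}(L),\quad \tau\in T_1 .
\]
Setting $z=1$ shows that $\gamma\in\gen{w(F)}$. Therefore
\[
u_I:=[z,g_{i_1},\dots,g_{i_n}]\tau^{-1}\in T\cap\gen{w(\Delta)}.
\]

2) Let $H$ be the closure of the image of $L$, an open normal subgroup of $G$,
and let $(H_j)$ be its closed lower central series. For $a\in G$, write
$u_I(a)\in\gen{w(G)}$ for the value of $u_I$ at $z=a$.

Let $j\ge n+1$, $a\in H_{n+1}$ and $b\in H_j$. Modulo $H_{j+n+1}$, every
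conjugate of $a$ commutes with every conjugate of $b$, and every element of
$T_1$ vanishes at $z=b$. Since $T$ is freely generated by the $F$-conjugates of
$z$, we get
\[
u_I(ab)\equiv u_I(a)u_I(b)\equiv u_I(a)\,[b,g_{i_1},\dots,g_{i_n}]
\pmod{H_{j+n+1}}.
\]
The group $H_{j+n}/H_{j+n+1}$ is central in $H/H_{j+n+1}$, and each of its
elements has the form $\prod_I[b_I,g_{i_1},\dots,g_{i_n}]$ with $b_I\in H_j$.
Successive approximation now shows that every element of $H_{2n+1}$ has the
form $\prod_Iu_I(a_I)$, with $a_I\in H_{n+1}$, modulo any given $H_j$. Since
$\bigcap_jH_j=1$, by compactness it has this form exactly. Thus
$H_{2n+1}\le\gen{w(G)}$. So $G/\gen{w(G)}$ is virtually nilpotent, and it lies
in $\fV$.
\end{proof}

By a \emph{tower} we mean a finite group
\[
G=(\cdots(D_1\ltimes D_2)\ltimes\cdots)\ltimes D_n,
\]
given with this decomposition, where each $D_j$ is a $p_j$-group for a prime
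$p_j$. For a set $\pi$ of primes, let $G_\pi$ be the product of those $D_j$
with $p_j\in\pi$. Since $D_i$ normalizes $D_j$ for $i<j$, this is a
$\pi$-subgroup of $G$.

Every finite soluble group $G$ is a quotient of a tower. Indeed, if $G\ne1$
then its Fitting subgroup is not contained in its Frattini subgroup. So $G=HD$
with $H$ a proper subgroup and $D$ a normal $p$-subgroup. By induction $H$ is a
quotient of a tower $\hat H$, and then $G$ is a quotient of $\hat H\ltimes D$.

\begin{lem}\label{tower}
Let $G$ be a tower and $g_1,\dots,g_m\in G$. There is a homomorphism
$\rho\colon F_m\to G$ such that the following hold, where
$k_i=\rho(x_i)^{-1}g_i$.

{\rm (i)} Each $\rho(U_v)$ is nilpotent, and for every prime $q$ its Sylow
$q$-subgroup lies in $G_q$.

{\rm (ii)} For every prime $q$, the group
\[
E_q(\rho)=\gen{k_1,\dots,k_m,\ O_{q'}(\rho(U_v))\ (v\in Y)}
\]
has no quotient of order $q$.
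\end{lem}

\begin{proof}
We use induction on the length of the tower, the trivial group being clear.
Write $G=H\ltimes D$, with $H$ a shorter tower and $D$ a $p$-group. Let
$\rho_0\colon F_m\to H$ satisfy (i) and (ii) for the projections of the $g_i$
to $H$.

1) Write $\rho_0(U_v)=B_v\times P_v$, where $B_v$ is a $p'$-group and $P_v$ is
a $p$-group. By (i), the group $A$ generated by all the $B_v$ lies in $H_{p'}$.
In particular, $A$ has order prime to $p$.

For $\delta=(\delta_1,\dots,\delta_m)\in C_D(A)^m$, define $\rho_\delta$ by
$\rho_\delta(x_i)=\rho_0(x_i)\delta_i$. By \eqref{shift}, Lemma \ref{path}
applies with $M_v=C_D(B_v)$. It gives
\[
\rho_\delta(U_v)\le B_v\times\bigl(P_v\,C_D(B_v)\bigr).
\]
The second factor is a subgroup of $H_pD=G_p$. So $\rho_\delta$ satisfies (i).
Moreover $\rho_\delta(U_v)$ projects onto $\rho_0(U_v)$, and hence
\begin{equation}\label{fixed}
O_{p'}(\rho_\delta(U_v))=B_v\qquad\text{for all }\delta\in C_D(A)^m.
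\end{equation}

2) For each prime $q$, the group $E_q(\rho_\delta)$ projects onto
$E_q(\rho_0)$, and the kernel is a $p$-group. So (ii) holds for all $q\ne p$,
whatever $\delta$ is.

By \eqref{fixed} we have $E_p(\rho_\delta)=\gen{k_1,\dots,k_m,A}$. Choose
$\delta$ so that this group, call it $E$, has least possible order. Suppose
that there is an epimorphism $\chi\colon E\to C_p$. As $E_p(\rho_0)$ has no
quotient of order $p$, the map $\chi$ is non-trivial on $W=E\cap D$. The
$p'$-group $A$ normalizes the $p$-group $W$, so $W=[W,A]\,C_W(A)$. Hence
$\chi(C_W(A))=C_p$.

Choose $\epsilon_i\in C_W(A)$ with $\chi(\epsilon_i)=\chi(k_i)$, and replace
$\delta_i$ by $\delta_i\epsilon_i\in C_D(A)$. This replaces $k_i$ by
$\epsilon_i^{-1}k_i\in\ker\chi$. Since also $A\le\ker\chi$, the new group
$E_p$ is a proper subgroup of $E$. This contradicts the choice of $\delta$, so
(ii) holds for $q=p$ as well.
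\end{proof}

Theorem \ref{sol} now follows.

\begin{proof}[Proof of Theorem \ref{sol}]
By Lemma \ref{nil}, it suffices to verify the hypothesis of
Lemma \ref{compact} for all finite soluble groups $\bar G$, with $\fX$ the
class of nilpotent groups. The conditions pass to quotients, so we may assume
that $\bar G$ is a tower.

Take $\rho$ and $k_i$ as in Lemma \ref{tower}, and put
$E=\gen{k_1,\dots,k_m,\rho(Z)}$. For each prime $q$, the subgroup $E_q(\rho)$
of $E$ contains the $k_i$ and has trivial image in every $q$-group. So the
$k_i$ have trivial image in $E/E'$, and $E=E'\gen{\rho(Z)}$. Since $E$ is
soluble, Theorem \ref{NS} applies with $r=m+|Z|$. It gives
$k_i\in E'\subseteq\rho(Z)^{[f]}$, with $f$ independent of $\bar G$ and of the
$g_i$.
\end{proof}

\section{Width results for insoluble groups}

In this section we complete the proof of Theorem \ref{law}. By
\cite[Theorem 2.1]{LST2} (or already by \cite{Sh}) we can fix an integer $t$
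such that
\begin{equation}\label{three}
w(T)^3=T\quad\text{for every non-abelian finite simple group $T$ with }|T|>t.
\end{equation}
The non-abelian simple groups of order at most $t$ will be called \emph{small}.
They may satisfy the law $w=1$, and most of the work below is due to them.

The proof depends on three lemmas.

\begin{lem}\label{bounded}
Let $E$ be a finite $r$-generator group, and let $X\subseteq E$ satisfy
$|X|\le r$ and $E=E'\gen X$. Suppose that $X$ is not contained in the kernel of
any epimorphism from $E$ to a small simple group. Then
$E'\subseteq(X\cup w(E))^{[f]}$, where $f$ depends only on $r$ and $t$.
\end{lem}

\begin{proof}
Put $S=X\cup w(E)$. Here ``bounded'' means bounded in terms of $r$ and $t$.
The group $E/E_0$ is a subdirect product of almost simple groups. By Schreier's
conjecture it has a normal subgroup $\Sigma=T_1\times\dots\times T_s$ with
soluble quotient, where the $T_i$ are non-abelian simple and normal in $E/E_0$.

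By \eqref{three}, each element of the product of the $T_i$ which are not small
is a product of three values of $w$. Now let $T_i$ be small. If $X$ centralized
$T_i$, then the almost simple group induced by $E$ on $T_i$ would be perfect,
since $E=E'\gen X$. It would therefore equal $T_i$, contrary to hypothesis. So
some $x\in X$ acts non-trivially on $T_i$. The elements $[a,x]^b$, with
$a,b\in T_i$, form a normal subset of $T_i$ which contains $1$ and generates
$T_i$. Hence every element of $T_i$ is a product of $t$ of them. We can do this
simultaneously in all the small factors assigned to the same $x$. So $\Sigma$
lies in the image of $S^{[3+2tr]}$.

Theorem \ref{NS}, applied to the soluble group $(E/E_0)/\Sigma$, now shows that
the image of $E'$ in $E/E_0$ lies in the image of $S^{[f_1]}$, with $f_1$
bounded. So each of $r$ generators of $E$ lies in $E_0\gen XS^{[f_1]}$. Adjoin
to $X$ the conjugates of elements of $S$ occurring in these $r$ expressions.
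We obtain a set $X_1$ of bounded size with $E=E_0\gen{X_1}=E'\gen{X_1}$. A
second application of Theorem \ref{NS} finishes the proof.
\end{proof}

Let $M=\prod_{\omega\in\Omega}T_\omega$ be a direct product of copies of a
non-abelian finite simple group $T$. For $\Theta\subseteq\Omega$ put
$M_\Theta=\prod_{\omega\in\Theta}T_\omega$. A \emph{diagonal} of $M_\Theta$ is
a subgroup which projects isomorphically onto each of its factors. We use the
standard fact that a subgroup of $M$ whose projection to each $T_\omega$ is
trivial or surjective is a direct product of diagonals of groups $M_\Theta$,
for pairwise disjoint sets $\Theta$.

\begin{lem}\label{lifts}
Let $M$ as above be normal in a finite group $K$, and let $a_1,\dots,a_4\in K$.
We can multiply the $a_j$ by elements of $M$ so that the following hold.

{\rm (i)} For each $\omega\in\Omega$, the normalizer of $T_\omega$ in
$\gen{a_1,a_2}$ induces on $T_\omega$ a group containing $\Inn(T_\omega)$.

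{\rm (ii)} If $\Theta$ is a $K$-orbit on $\Omega$ with $|\Theta|\ge2$, then no
diagonal of $M_\Theta$ is normalized by both $a_3$ and $a_4$.
\end{lem}

\begin{proof}
(i) Let $\Theta$ be an orbit of $\gen{a_1,a_2}$. Its Schreier graph has
$2|\Theta|$ edges, so at least two of them lie outside a given spanning tree.
Each edge carries an isomorphism $T_\omega\to T_{\omega a_j}$. Multiplying
$a_j$ on the left by an element of $T_\omega$ composes this isomorphism with an
arbitrary inner automorphism, and changes no other edge. So the automorphisms
$\alpha_1,\alpha_2$ of $T$ given by two of the fundamental cycles can be varied
independently in their cosets modulo $\Inn(T)$.

By Dalla Volta and Lucchini \cite{DL}, an almost simple group is $2$-generated
if its quotient by the socle is. This applies to
$\gen{\Inn(T),\alpha_1,\alpha_2}$. By Gasch\"utz's lemma \cite{Ga}, we may then
choose $\alpha_1,\alpha_2$ in their cosets so that they generate this group.
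This gives (i) at one point of $\Theta$, hence at every point. Different orbits
are treated independently.

(ii) Let $n=|\Theta|$, and multiply $a_3,a_4$ by independent random elements of
$M_\Theta$. A diagonal is its own normalizer in $M_\Theta$. So a given diagonal
is normalized by both elements with probability at most $|T|^{-2(n-1)}$. There
are $|\Aut(T)|^{n-1}$ diagonals, and $|\Aut(T)|<|T|^2$ because $T$ is
$2$-generated. So a suitable choice exists. Again, different orbits are treated
independently.
\end{proof}

\begin{lem}\label{general}
Let $G$ be a finite group and $g_1,\dots,g_m\in G$. There are a homomorphism
$\rho\colon F_m\to G$ and elements $a_1,\dots,a_4\in G$ such that the following
hold, where
\[
k_i=\rho(x_i)^{-1}g_i,\qquad H=\gen{k_1,\dots,k_m,a_1,\dots,a_4},\qquad
E=\gen{H,\rho(Z)}.
\]

{\rm (i)} Every non-abelian chief factor of $\rho(U_1)$ has order at most $t$.

{\rm (ii)} $H$ is perfect.

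{\rm (iii)} No epimorphism from $E$ to a small simple group is trivial on
$\rho(Z)$.
\end{lem}

\begin{proof}
We use induction on $|G|$, the trivial group being clear. Let $M$ be a minimal
normal subgroup, and let $\bar\rho,\bar a_j,\bar k_i,\bar H,\bar E$ be a
solution in $G/M$. We shall lift it to $G$.

1) Suppose that $M$ is abelian. Choose lifts $k_i$ and $a_j$ of $\bar k_i$ and
$\bar a_j$ so that the group $H$ which they generate has least order. As
$\bar H$ is perfect, $H'$ also contains a set of lifts, so $H=H'$. Put
$\rho(x_i)=g_ik_i^{-1}$. Then $\rho$ lifts $\bar\rho$. Properties (i) and (iii)
are inherited from $G/M$, because $M$ is abelian.

2) From now on $M=\prod_{\omega\in\Omega}T_\omega$, where $T_\omega\cong T$ is
non-abelian simple. Let $K$ be the inverse image of $\bar E$ in $G$. If $T$ is
small, let $\Omega_0$ be the set of $\omega$ such that $K$ normalizes
$T_\omega$ and induces only inner automorphisms on it. If $T$ is not small, let
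$\Omega_0=\emptyset$. Put $\Omega_1=\Omega\setminus\Omega_0$.

Let $P$ be a Sylow $2$-subgroup of $M$. By the Frattini argument
$G=N_G(P)M$, so $\bar\rho$ lifts to a homomorphism
$\rho_0\colon F_m\to N_G(P)$. Each $\rho_0(x_i)^{-1}g_i$ lies in $K$. So there
is $\delta_i\in M_{\Omega_0}$ such that
\[
k_i=\delta_i^{-1}\rho_0(x_i)^{-1}g_i\quad\text{centralizes }M_{\Omega_0}.
\]
Define $\rho(x_i)=\rho_0(x_i)\delta_i$. In the same way, choose lifts $a_j$ of
the $\bar a_j$ which centralize $M_{\Omega_0}$. Then adjust them by
Lemma \ref{lifts}, applied to the normal subgroup $M_{\Omega_1}$ of $K$. The
resulting group $H$ centralizes $M_{\Omega_0}$.

3) We prove (i). Put $Q=\rho(U_1)$. By induction we need only consider the
chief factors of $Q$ inside $Q\cap M$. The group $N_M(P)$ is soluble, by the
odd order theorem. If $T$ is not small, then $\rho=\rho_0$ and
$Q\cap M\le N_M(P)$, so there is nothing more to prove.

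Let $T$ be small. For a vertex $v$ of $Y$, let $\Theta_v$ be the set of
$\omega$ such that $\rho_0(U_v)$ normalizes $T_\omega$. Since
$\rho_0(U_v)\le K$, we have $\Omega_0\subseteq\Theta_v$. By \eqref{shift},
Lemma \ref{path} applies with $M_v=M_{\Theta_v}$. Writing $\Theta$ for
$\Theta_v$ at the vertex $v=1$, we get $Q\le N_G(P)M_\Theta$. Now $N_M(P)$ is
the direct product of its intersections with the $T_\omega$. It follows that
$Q\cap M_{\Omega\setminus\Theta}\le N_M(P)$, so this normal subgroup of $Q$ is
soluble. Also $Q$ normalizes each $T_\omega$ with $\omega\in\Theta$. Taking the
kernels of the projections to these factors in turn, we obtain a $Q$-invariant
series from $Q\cap M$ to $Q\cap M_{\Omega\setminus\Theta}$ whose factors embed
in $T$. This proves (i).

4) We prove (ii). Since $H$ centralizes $M_{\Omega_0}$, we have
$H\cap M\le M_{\Omega_1}$. By Lemma \ref{lifts}(i), for $\omega\in\Omega_1$ the
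projection of $H\cap M$ to $T_\omega$ is normal in $T_\omega$, hence trivial or
surjective. So $H\cap M$ is a direct product of copies of $T$. As $\bar H$ is
perfect, so is $H$.

5) We prove (iii). Suppose that $\varphi\colon E\to S$ is an epimorphism onto a
small simple group, trivial on $\rho(Z)$. Then $\varphi(H)=S$. By induction
$\varphi$ does not factor through $\bar E$, so $\varphi(E\cap M)=S$. Since $H$
centralizes $M_{\Omega_0}$, we have $[H,E\cap M]\le M_{\Omega_1}$. Therefore
$\varphi$ maps the normal subgroup $J=E\cap M_{\Omega_1}$ of $E$ onto
$[S,S]=S$.

As in step 4), $J$ is a direct product of diagonals. So $S\cong T$, and $T$ is
small. Exactly one of these diagonals, say $\Delta$, is not in $\ker\varphi$.
Consequently $\Delta$ is normal in $E$, and $E=\Delta\times\ker\varphi$. Thus
$E$ induces only inner automorphisms on $\Delta$.

Let $\omega\in\Omega_1$ be such that $\Delta$ projects onto $T_\omega$, and let
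$\Theta$ now be the orbit of $\omega$ under $K=EM$. The projection of $\Delta$
to $M_\Theta$ is a diagonal normalized by $a_3$ and $a_4$. By
Lemma \ref{lifts}(ii) we have $\Theta=\{\omega\}$. The projection
$\Delta\to T_\omega$ is then an isomorphism commuting with the action of $E$.
So $E$, and with it $K$, induces only inner automorphisms on $T_\omega$. Hence
$\omega\in\Omega_0$, a contradiction.
\end{proof}

We are ready for the proof of the main structural result.

\begin{proof}[Proof of Theorem \ref{law}]
Let $\fX$ be the class of finite groups in which the $t!$th powers generate a
soluble subgroup. It is closed under subgroups and quotients. An inverse limit
$Q$ of groups in $\fX$ has a closed normal prosoluble subgroup $Q_1$ with
$Q/Q_1\in\fB_{t!}$. By Theorem \ref{sol}, the image of $Q_1$ in $Q/\gen{w(Q)}$
lies in $\fV$. So $Q/\gen{w(Q)}$ is an SB-group, and $Q$ is tame.

It remains to verify the hypothesis of Lemma \ref{compact} for this class $\fX$
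and an arbitrary finite group $\bar G$. Given $g_1,\dots,g_m\in\bar G$, take
$\rho$, $k_i$, $H$ and $E$ from Lemma \ref{general}. By (i), the $t!$th powers
in $\rho(U_1)$ centralize all its non-abelian chief factors, so they generate a
soluble subgroup. Thus $\rho(U_1)\in\fX$.

By (ii) we have $H\le E'$, and so $E=E'\gen{\rho(Z)}$. By (iii) we can apply
Lemma \ref{bounded} with $X=\rho(Z)$ and $r=m+4+|Z|$. It gives
\[
\rho(x_i)^{-1}g_i=k_i\in E'\subseteq\bigl(\rho(Z)\cup w(\bar G)\bigr)^{[f]},
\]
where $f$ depends only on $w$ and $m$. By Lemma \ref{compact}, every profinite
group is tame.
\end{proof}

\section{Lower bounds for the width}

In this section we explain why Theorem \ref{main} is best possible. First, it
covers every non-trivial word for which its conclusion holds.

\begin{thm}\label{class}
For a non-trivial word $w\in F$, the following are equivalent.

{\rm (i)} $w\notin F''(F')^p$ for every prime $p$.

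{\rm (ii)} For every $d$, the width of $w$ is bounded in finite $d$-generator
groups.

{\rm (iii)} $\gen{w(G)}$ is closed in every finitely generated profinite group
$G$.

{\rm (iv)} For every prime $p$, $\gen{w(G)}$ is closed in every finitely
generated pro-$p$ group $G$.
\end{thm}

\begin{proof}
Theorem \ref{main} shows that (i) implies (ii). Suppose that $w$ has width at
most $f$ in all finite continuous quotients of a profinite group $G$. Then the
compact set $w(G)^{[f]}$ contains the closure of $\gen{w(G)}$. So (ii) implies
(iii), which contains (iv). Finally, Jaikin-Zapirain \cite[Theorem 1.1]{Ja}
shows that if $1\ne w\in F''(F')^p$, then $\gen{w(G)}$ fails to be closed in
some finitely generated pro-$p$ group $G$. So (iv) implies (i).
\end{proof}

\begin{cor}\label{engel}
For all $n$ and $d$, the $n$th Engel word $[x,y,\dots,y]$ has bounded width in
finite $d$-generator groups. Its verbal subgroup is closed in every finitely
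generated profinite group.
\end{cor}

\begin{proof}
Identify the base group of $C_p\wr\Z$ with $\mathbb{F}_p[u,u^{-1}]$. Let $x$ be
the element $1$ of this ring, and let $y$ be the generator of $\Z$, acting as
multiplication by $u$. The Engel word takes the value $(u-1)^n\ne0$. So it is a
J-word.
\end{proof}

Second, the bound $f(w,d)$ must depend on both of its arguments. For $p$ odd,
the free $d$-generator group of class $2$ and exponent $p$ contains at most
$p^{2d}$ commutators, while its derived subgroup has order $p^{d(d-1)/2}$.
Hence $f([x,y],d)\ge(d-1)/4$. Kassabov and Nikolov \cite{KN} constructed words
$w$ and finite simple groups $T$ such that $w$ has arbitrarily large width in
$T$. If $y$ is a new variable, then $w\,y^{|T|}$ is a J-word with the same
values on $T$. So, unlike the bounds in \cite{LST1} and \cite{LST2} for large
simple and quasisimple groups, $f(w,2)$ cannot be made independent of $w$.

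\begin{thebibliography}{LST2}

\bibitem[BM]{BM} R. G. Burns and Yu. Medvedev, Group laws implying virtual
nilpotence, \emph{J. Aust. Math. Soc.} \textbf{74} (2003), 295--312.

\bibitem[DL]{DL} F. Dalla Volta and A. Lucchini, Generation of almost simple
groups, \emph{J. Algebra} \textbf{178} (1995), 194--223.

\bibitem[Ga]{Ga} W. Gasch\"utz, Zu einem von B. H. und H. Neumann gestellten
Problem, \emph{Math. Nachr.} \textbf{14} (1955), 249--252.

\bibitem[Ja]{Ja} A. Jaikin-Zapirain, On the verbal width of finitely generated
pro-$p$ groups, \emph{Rev. Mat. Iberoam.} \textbf{24} (2008), 617--630.

\bibitem[KN]{KN} M. Kassabov and N. Nikolov, Words with few values in finite
simple groups, arXiv:1112.5484.

\bibitem[LST1]{LST1} M. Larsen, A. Shalev and P. H. Tiep, The Waring problem
for finite simple groups, \emph{Ann. of Math.} \textbf{174} (2011), 1885--1950.

\bibitem[LST2]{LST2} M. Larsen, A. Shalev and P. H. Tiep, Waring problem for
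finite quasisimple groups, arXiv:1107.3341.

\bibitem[LiSh]{LiSh} M. W. Liebeck and A. Shalev, Diameters of finite simple
groups: sharp bounds and applications, \emph{Ann. of Math.} \textbf{154}
(2001), 383--406.

\bibitem[N1]{N1} N. Nikolov, Algebraic properties of profinite groups, survey
article, 2011.

\bibitem[N2]{N2} N. Nikolov, Verbal width in anabelian groups,
arXiv:1401.3552.

\bibitem[NST]{NST} N. Nikolov, J. Schneider and A. Thom, Some remarks on
finitarily approximable groups, \emph{J. \'Ec. polytech. Math.} \textbf{5}
(2018), 239--258.

\bibitem[NS1]{NS1} N. Nikolov and D. Segal, On finitely generated profinite
groups, I: strong completeness and uniform bounds, \emph{Ann. of Math.}
\textbf{165} (2007), 171--238.

\bibitem[NS2]{NS2} N. Nikolov and D. Segal, Powers in finite groups,
\emph{Groups Geom. Dyn.} \textbf{5} (2011), 501--507.

\bibitem[NS3]{NS3} N. Nikolov and D. Segal, Generators and commutators in
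finite groups; abstract quotients of compact groups, \emph{Invent. Math.}
\textbf{190} (2012), 513--602.

\bibitem[Ro]{Ro} V. A. Roman'kov, Width of verbal subgroups in solvable groups,
\emph{Algebra and Logic} \textbf{21} (1982), 41--49.

\bibitem[Se1]{Se1} D. Segal, Closed subgroups of profinite groups,
\emph{Proc. London Math. Soc.} \textbf{81} (2000), 29--54.

\bibitem[Se2]{Se2} D. Segal, \emph{Words: Notes on Verbal Width in Groups},
London Math. Soc. Lecture Note Ser. \textbf{361}, Cambridge Univ. Press, 2009.

\bibitem[Sh]{Sh} A. Shalev, Word maps, conjugacy classes, and a noncommutative
Waring-type theorem, \emph{Ann. of Math.} \textbf{170} (2009), 1383--1416.

\bibitem[Ze]{Ze} E. I. Zelmanov, Solution of the restricted Burnside problem
for groups of odd exponent, \emph{Math. USSR-Izv.} \textbf{36} (1991), 41--60;
Solution of the restricted Burnside problem for $2$-groups,
\emph{Math. USSR-Sb.} \textbf{72} (1992), 543--565.

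\end{thebibliography}

\end{document}
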